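\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\def\CC{\mathbb{C}}\def\RR{\mathbb{R}}
\def\cP{\mathcal{P}}\def\cZ{\mathcal{Z}}\def\cD{\mathcal{D}}
\def\e{\varepsilon}\def\d{\partial}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}

\begin{document}
\title[Failure of analytic hypoellipticity at isolated points]{Failure of
analytic hypoellipticity at isolated degenerate points in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf ABSTRACT} Let $X,Y$ be linearly independent analytic vector
fields in $\RR^3$ which define a contact structure except at one point $p$.
We prove that $X^2+Y^2$ is not analytic hypoelliptic at $p$, as Treves'
conjecture predicts, whenever $\det(X,Y,[X,Y])$ has a definite weighted
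homogeneous leading part there. No symmetry is assumed and no exceptional
operators are excluded. For a Morse zero the optimal Gevrey exponent is
$4/3$. The proof rests on nonlinear eigenvalues of planar magnetic
Laplacians, whose existence is forced by a logarithmic term in the
determinant.

\section{Introduction and result}

Let $G^s$, $s\ge1$, be the Gevrey classes, so that $G^1=C^\omega$. An operator
$P$ is $G^s$ hypoelliptic at a point $p$ if $u\in G^s$ near $p$ whenever
$Pu\in G^s$ near $p$. For $s=1$ this is analytic hypoellipticity.

Sums of squares of analytic vector fields satisfying the bracket condition
are $C^\infty$ hypoelliptic \cite{H}, but they can have non-analytic solutions
\cite{BG}. Treves conjectured that they are analytic hypoelliptic exactly when
all Poisson strata of the characteristic variety are symplectic \cite{T2}.
Sufficiency fails in dimension at least four \cite{ABM}. Our subject is
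necessity, for
\begin{equation}\label{P}
P=X^2+Y^2+c_1X+c_2Y+c_0 ,
\end{equation}
where $X,Y$ are linearly independent real analytic vector fields in $\RR^3$
and the $c_j$ are analytic and complex valued. The degeneracy is measured by
the Levi function $\lambda=\det(X,Y,[X,Y])$.

Where $\lambda\ne0$, $P$ is analytic hypoelliptic \cite{Ta,T1,M2}. So are
certain operators for which $\lambda$ vanishes on a curve transverse to $X,Y$
\cite{GS}. The negative results of Helffer \cite{He}, Pham The Lai and Robert
\cite{PR}, Hanges and Himonas \cite{HH}, Christ \cite{C1,C2}, Hoshiro
\cite{Ho} and O.~and R.~D.~Costin \cite{CC} in $\RR^3$ concern operators that
degenerate on a whole plane and commute with translations along it. Separation
of variables then leads to an ordinary differential equation.

An isolated zero of $\lambda$ admits no such reduction. Its planar analogue
was treated by M\'etivier \cite{M1} in an example, and by Christ \cite{C4} for
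generic pairs of vector fields. In three dimensions, we know of this kind of
obstruction only in particular examples; see \cite{C3} and \cite[\S10]{C4}.

We show that $P$ fails to be analytic hypoelliptic at every isolated zero of
$\lambda$ with a definite leading part, in any multiplicity and for all lower
order terms. This includes every isolated zero at which the Hessian of
$\lambda$ is nondegenerate on the plane spanned by $X,Y$. In that case, and
when the leading part is homogeneous in the ordinary sense, we also find the
exact Gevrey threshold.

This agrees with the conjecture. The characteristic variety is a line bundle,
symplectic over $\{\lambda\ne0\}$. The only other strata lie in the fibre over
$p$, and they have dimension one. We do not settle isolated zeros without a
definite leading part, such as $\lambda=z_1^2+z_2^4+t^2$.

\section{Outline of proof}

Call coordinates $(z,t)\in\RR^2\times\RR$ centered at $p$ \emph{normal} if
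$X(0)=\d_{z_1}$, $Y(0)=\d_{z_2}$, and $z\cdot\d_z$ lies in the span of $X,Y$
everywhere. Give $z_1,z_2$ weight $1$, and give $t$ a weight $w>0$. We call $p$
a \emph{definite zero} if, for some normal coordinates and some $w$, the part
$B$ of lowest weight in the Taylor series of $\lambda$ vanishes at $0$ and
nowhere else in $\RR^3$. Let $d$ be the weight of $B$. Then $d\ge2$ and
$w\le d/2$. Put
$$m=d+2,\qquad s_0=\frac m{m-w}>1 .$$

Normal coordinates exist. Start from coordinates with the required $X(0),Y(0)$.
Lift the segment from $z$ to $0$ to a curve through $(z,t)$ tangent to the span
of $X,Y$, and replace $t$ by the height of its endpoint. This changes $t$ by
terms of weight at least $\min(2,1+w)$. So for $w<2$ the condition on
$z\cdot\d_z$ can be omitted from the definition of a definite zero.

\begin{Theorem}\label{main}
Let $p$ be a definite zero of $\lambda$.

(i) $P$ is not $G^s$ hypoelliptic at $p$ for any $s\in[1,s_0)$. In particular,
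$Pu=0$ has a smooth solution near $p$ which is analytic everywhere except
at $p$.

(ii) If $w\le1$, then $P$ is $G^s$ hypoelliptic at $p$ for all $s\ge s_0$.
\end{Theorem}

The second sentence of (i) follows from the case $s=1$ by subtracting a
Cauchy--Kovalevskaya solution.

\begin{Corollary}
(a) If the first nonzero homogeneous Taylor polynomial of $\lambda$ at $p$ is
definite, of degree $d>0$, then $P$ is $G^s$ hypoelliptic at $p$ exactly for
$s\ge(d+2)/(d+1)$.

(b) If $p$ is an isolated zero and the Hessian of $\lambda$ is nondegenerate
on the span of $X(p),Y(p)$, then $P$ is not analytic hypoelliptic at $p$. The
threshold is $4k/(4k-1)$ for some integer $k\ge1$.

(c) Suppose that an analytic operator on a compact analytic three-manifold has
the form \eqref{P} near a definite zero. Then it is not globally analytic
hypoelliptic.
\end{Corollary}

\begin{proof}
For (a) take $w=1$. For (b), straighten the curve $\nabla_z\lambda=0$. Then
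$\pm\lambda=Q(z)+ct^{2k}+\cdots$ with $Q$ positive definite and $c>0$, and we
take $w=1/k$. For (c), let $u$ be the solution in (i), defined on a ball $V$.
The sheaf of real analytic functions has no first cohomology \cite{Gr}. Hence
$u=v_1-v_2$ on $V\setminus\{p\}$, with $v_1$ analytic on $V$ and $v_2$ analytic
off $p$. The function equal to $u-v_1$ on $V$ and to $-v_2$ off $p$ is smooth
and not analytic, and its image is analytic.
\end{proof}

We may assume $B\ge0$. Write $z^\perp=(-z_2,z_1)$ and
$\alpha_0(z,t)=\int_0^1rB(rz,t)\,dr$. The model for $P$ at high frequency is
the magnetic Laplacian on $\RR^2$ with field $B(\cdot,\zeta)$,
$$L(\zeta)=-\big(\nabla+i\alpha_0(z,\zeta)z^\perp\big)^2,\qquad\zeta\in\RR .$$
In \S\ref{model} we continue this family to complex $\zeta$ and define its set
$\cZ$ of nonlinear eigenvalues. Theorem \ref{main}(i) is the combination of
the next two statements.

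\begin{Proposition}\label{reduce}
If $\cZ\ne\emptyset$, then $P$ is not $G^s$ hypoelliptic at $p$ for
$1\le s<s_0$.
\end{Proposition}

\begin{Proposition}\label{exist}
$\cZ\ne\emptyset$ for every positive definite weighted homogeneous $B$.
\end{Proposition}

Testing $P$ on rescaled plane waves follows Ole\u{\i}nik and Radkevi\v{c}
\cite{OR} and Christ \cite{C3,C4}. The idea that a determinant without zeros
must have a polynomial logarithm is also Christ's \cite{C2}. Two things are
different here.

First, a complex magnetic potential is not a small perturbation at infinity.
We remove it by an explicit deformation of the plane, in the spirit of
\cite{AC}, which makes the structure nearly Heisenberg far from $p$.

Second, the leading term of $\log\det L(\zeta)$ is a polynomial in $\zeta$ and
gives no information. We use the next term,
$\frac1{48\pi}\int|\nabla\log B|^2$, which contains a nonzero multiple of
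$\log\zeta$. It has the form of Polyakov's conformal anomaly \cite{Po} for the
metric $B|dz|^2$. Formal expansions of this type are known in physics
\cite{GuS}; we prove what we need.

\section{Main Proofs}

\subsection{Notations}
Positive constants $c,C$ do not depend on the small parameter $\e$ or on
orders of differentiation. We write $f\approx g$ if $cg\le f\le Cg$. The dot
product is bilinear. We put $\rho=|z|+|t|^{1/w}$ and $\omega=1+\rho$.

We use two known facts: $P$ is $C^\infty$ hypoelliptic \cite{H}, and it is
$G^s$ hypoelliptic for all $s\ge1$ at points where $\lambda\ne0$
\cite{Ta,T1,M2}.

\subsection{General setting}\label{setting}
In normal coordinates the span of $X,Y$ has the basis
$X_j=\d_{z_j}+\alpha z_j^\perp\d_t$, $j=1,2$, with $\alpha$ analytic, and
$$[X_1,X_2]=(2\alpha+z\cdot\nabla_z\alpha)\,\d_t .$$
After multiplying $\lambda$ by a unit, we have
$\lambda=2\alpha+z\cdot\nabla_z\alpha$, that is,
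$\alpha=\int_0^1r\lambda(rz,t)dr$. Hence $\alpha\approx\lambda\approx\rho^d$
on a small set $U=\{\rho<r_0\}$. Also
$-P=\sum X_j^*g_{jk}X_k+b\cdot(X_1,X_2)+b_0$, where $g$ is real and symmetric
and $g(0)=I$.

From now on the original variable is called $x$, and we rescale:
$$x=(\e z,\e^wt),\qquad h=\e^{m-w}.$$
We keep the names $\alpha,\lambda$ for $\e^{-d}\alpha(x)$ and
$\e^{-d}\lambda(x)$. Then $\e X_j=\d_{z_j}+\alpha z_j^\perp h\d_t$. A subscript
$0$ denotes the locally uniform limit of a coefficient as $\e\to0$; thus
$\lambda_0=B$.

A \emph{symbol of order $k$} is a function which, about each real point with
$x\in U$, is holomorphic and $O(\omega^k)$ on the polydisc of radii $c\omega$
in $z$ and $c\omega^w$ in $t$, uniformly in $\e$. So $\alpha$ and $\lambda$
have order $d$. Put
$$\mu=(1+\alpha^2)^{1/4},\qquad y=\mu z,\qquad
J=\det\frac{\d y}{\d z}=\frac{2+\alpha\lambda}{2\mu^2}\approx\omega^d .$$
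The map $z\mapsto y$ is increasing on each ray, so $(y,t)$ are coordinates.
Differentiation in $t$ at fixed $y$ is the vector field
$$T=\d_t+\kappa\,z\cdot\d_z,\qquad
\kappa=-\frac{\alpha\,\d_t\alpha}{2+\alpha\lambda},$$
and $\kappa$ has order $-w$. The flow of $T$ therefore exists for small complex
times. For some $\delta_1>0$, which we may decrease, every symbol $f$ of order
$k$ used below extends as $f(y,t+\sigma)$ to $|\sigma|\le\delta_1$, and
\begin{equation}\label{cauchy}
|T^jf|\le Cj!\,\delta_1^{-j}\omega^k .
\end{equation}
Define
$$D=-ihT,\qquad H=\nabla_y+iy^\perp D,\qquad
\gamma=(1-\alpha\mu^{-2})y^\perp,\qquad W=H-i\gamma D .$$
The Heisenberg fields $H_1,H_2$ commute with $D$, and $[H_1,H_2]=2iD$. Since
$1-\alpha\mu^{-2}=\mu^{-2}(\mu^2+\alpha)^{-1}$, the symbol $\gamma$ has
negative order $1-3d/2$.

Both $\e X_j$ and $W_j$ annihilate
$dt-h\alpha z^\perp\cdot dz=dt-h\alpha\mu^{-2}y^\perp\cdot dy$. Hence
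$\e X_j=\sum E_{jk}W_k$, with
$$E_{jk}=\e X_jy_k=\d_{z_j}y_k+O\big((\e\omega)^{m-w}\mu\big).$$
The matrix $\mu^{-1}\d y/\d z$ and its inverse are bounded. So for small $r_0$
and $\e$, the matrix $\Gamma=J^{-1}E^tgE$ is a uniformly positive definite
symbol of order $0$. We choose $\delta_1$ so that
$\re\Gamma(y,t+\sigma)\ge c$ for $|\sigma|\le\delta_1$.

With respect to the measure $dy\,dt$,
\begin{equation}\label{cP}
\cP:=-\e^2J^{-1}P=W^*\Gamma W+\e b'\cdot W+\e^2b_0' ,
\end{equation}
where $b',b_0'$ have order at most $0$. Let $\|\cdot\|$ be the norm of
$L^2(dy\,dt)$, let $\|u\|_1^2=\|Hu\|^2+\|u\|^2$, and let $\|\cdot\|_{-1}$ be
the dual norm.

Moving $D$ to the right, write $\cP=\sum_{l=0}^2\cP_lD^l$. Each $\cP_l$ is a
sum of terms $H_ifH_j$, $H_if$, $fH_j$ and $f$, with $f$ of order $0$. Let
$\cP_l^{(k)}$ be obtained by applying $T^k$ to these coefficients. For $u$
compactly supported in $U$, Leibniz' rule and \eqref{cauchy} give
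\begin{gather}
D^n\cP u=\sum_{k=0}^n\sum_{l=0}^2\binom nk(-ih)^k\cP_l^{(k)}D^{n-k+l}u,
\label{leib}\\
\|\cP_l^{(k)}u\|_{-1}\le Ck!\,\delta_1^{-k}\|u\|_1.\nonumber
\end{gather}

To pass between $\d_t$ and $T$ we use a standard form of partial ellipticity.

\begin{Lemma}\label{partial}
Let $Q$ be a second order operator with principal symbol $q$, and let $S$ be a
real vector field, on the unit ball of $\RR^3$. Assume that their coefficients
are holomorphic and bounded on a fixed complex neighborhood, that $|S|\ge c$,
and that $|q(\xi)|+|S(\xi)|^2\ge c|\xi|^2$. Let $\Lambda\ge N\ge2$. If
$$\|S^ku\|_{L^2}\le\Lambda^k,\qquad\|\d^\beta Qu\|_{L^2}\le\Lambda^{|\beta|}
\qquad(k,|\beta|\le N),$$
then $\|\d^\beta u\|_{L^2}\le(C\Lambda)^{|\beta|}$ on the ball of radius $1/2$
for $|\beta|\le N$. The same bound holds for powers of any vector field with
bounded holomorphic coefficients.
\end{Lemma}

The proof is in \S\ref{pfpartial}. We apply it on \emph{boxes}, that is,
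polydiscs about real points with radii $cr$ in $z$ and $c$ in $t$, where
$r=(1+|z|)\omega^{-w}$. After a box is scaled to unit size,
$$r\e X_j=\d_{z_j}+O\big((\e\omega)^{m-w}\big)\d_t,\qquad
T=\d_t+O(1)\d_z .$$
So the lemma applies uniformly to $Q=r^2\e^2P$ and to either $S=\d_t$ or $S=T$.
The number of boxes needed to cover a fixed compact subset of $U$, and all
Jacobians, are bounded by powers of $1/h$.

\subsection{The eigenvalue problem}\label{model}
For $\tau\ge1$ let $H^\tau=\nabla_y+i\tau y^\perp$ and
$V_\tau=\{v\in L^2(\RR^2):H^\tau v\in L^2\}$. For $|\im\zeta|<\delta_1$ define
$A_\tau(\zeta):V_\tau\to V_\tau^*$ by
$$\langle A_\tau(\zeta)v,\phi\rangle=\int\Gamma_0\,(H^\tau-i\tau\gamma_0)v\cdot
\overline{(H^\tau-i\tau\bar\gamma_0)\phi}\,dy ,$$
with the coefficients evaluated at $(y,\zeta)$. For real $\zeta$ this is the
form of $-(\nabla_z+i\tau\alpha_0z^\perp)^2$. By scaling, that operator is
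unitarily equivalent to $\tau^{2/m}L(\tau^{w/m}\zeta)$.

For real $\zeta$ and $\Lambda>0$ consider the regularized determinant
\cite{S2}
$$\cD_\Lambda(\zeta)={\det}_3\big(I-\Lambda(L(\zeta)+\Lambda)^{-1}\big).$$

\begin{Lemma}\label{spec}
(i) $A_\tau(\zeta)$ is a holomorphic Fredholm family of index $0$. It is
uniformly invertible for large $|\re\zeta|$.

(ii) There is a set $\cZ=\overline{\cZ}\subset\CC\setminus\RR$, with finitely
many points in each horizontal strip, such that $A_\tau(\zeta)$ is invertible
exactly when $\tau^{w/m}\zeta\notin\cZ$.

(iii) For large $\Lambda$, $\cD_\Lambda$ extends holomorphically to
$|\zeta|<c\Lambda^{w/2m}$ and vanishes there only on $\cZ$. It satisfies
$\log|\cD_\Lambda|\le C\Lambda^3$ and $\log\cD_\Lambda(0)\ge-C\Lambda^3$.
\end{Lemma}

The proof is in \S\ref{pfspec}.

\subsection{Existence of eigenvalues}
We need two terms of the heat kernel in a strong field.

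\begin{Lemma}\label{heat}
Let $k_0(\sigma)=(4\pi\sinh\sigma)^{-1}$. There are smooth, exponentially
decreasing functions $k_1,k_2$ on $[0,\infty)$, vanishing at $0$, with
\begin{equation}\label{const}
\int_0^\infty(k_1+k_2)\frac{d\sigma}\sigma=-\frac1{48\pi},
\end{equation}
and with the following property. Put $B=B(z,\zeta)$ and $\sigma=\theta B$, and
define $R$ by
\begin{equation}\label{exp}
e^{-\theta L(\zeta)}(z,z)=Bk_0(\sigma)+\frac{\Delta B}Bk_1(\sigma)
+\frac{|\nabla B|^2}{B^2}k_2(\sigma)+R .
\end{equation}
Then $\int_{\RR^2}\int_0^\infty|R|\,\theta^{-1}d\theta\,dz\to0$ as
$\zeta\to+\infty$.
\end{Lemma}

The proof is in \S\ref{pfheat} and the Appendix.

\medskip\noindent{\em Proof of Proposition \ref{exist}.}
Suppose $\cZ=\emptyset$. Fix $N$ with $Nw>6m$. By Lemma \ref{spec}(iii) and
the Borel--Carath\'eodory inequality,
\begin{equation}\label{zero}
\d_\zeta^N\log\cD_\Lambda=O(\Lambda^{3-Nw/2m})\to0\qquad(\Lambda\to\infty)
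\end{equation}
locally uniformly.

Put $\chi(\sigma)=1-e^{-\sigma}(1+\sigma+\sigma^2/2)$. For real $\zeta$,
summing over the eigenvalues gives
$$\log\cD_\Lambda(\zeta)=-\int_0^\infty\chi(\Lambda\theta)\,
\operatorname{Tr}e^{-\theta L(\zeta)}\frac{d\theta}\theta .$$
Let $K_j(v)=\int_0^\infty\chi(\sigma/v)k_j(\sigma)\,d\sigma/\sigma$. By Lemma
\ref{heat}, $\log\cD_\Lambda=-\Phi_\Lambda+o(1)$ as $\zeta\to+\infty$,
\emph{uniformly in $\Lambda$}, where
$$\Phi_\Lambda(\zeta)=\int\Big[BK_0(B/\Lambda)+\frac{\Delta B}BK_1(B/\Lambda)
+\frac{|\nabla B|^2}{B^2}K_2(B/\Lambda)\Big]dz .$$
Since $(v\d_v)^lK_j=O(v^{-3})$ at infinity, this integral converges and can be
differentiated in $\zeta$.

Write $k_0=(4\pi\sigma)^{-1}+\tilde k_0$. Then
$BK_0(B/\Lambda)=C\Lambda+B\tilde K_0(B/\Lambda)$, where $\tilde K_0$ is defined
from $\tilde k_0$. The functions $\tilde k_0,k_1,k_2$ are integrable for
$d\sigma/\sigma$. So each of $K=\tilde K_0,K_1,K_2$ is bounded and has a limit
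at $0$, and $(v\d_v)^lK$ is bounded and tends to $0$ at $0$ for $l\ge1$.

The $N$-th $\zeta$-derivative of the integrand is thus $O(\rho^{d-Nw})$,
uniformly in $\Lambda$, and we may let $\Lambda\to\infty$ under the integral.
We have $\d_\zeta^NB=0$ and $\int\Delta\,\d_\zeta^N\log B\,dz=0$. Also
$\Delta B/B=\Delta\log B+q$, where $q=|\nabla\log B|^2$. By \eqref{const},
$$\d_\zeta^N\Phi_\Lambda\to-\frac1{48\pi}\int\d_\zeta^Nq\,dz$$
locally uniformly in $\zeta>0$.

The function $q$ is homogeneous of weight $-2$, so
$w\zeta\d_\zeta q=-\operatorname{div}(zq)$. Hence
$$\int\d_\zeta q\,dz=-\frac{c_B}\zeta,\qquad
c_B=\frac1w\int_{|z|=1}q(z,0)\ \ge\ \frac{2\pi d^2}w>0 .$$
Therefore $\d_\zeta^N\Phi_\Lambda\to(c_B/48\pi)\,\d_\zeta^N\log\zeta$.

Now take the $N$-th finite difference at the points
$\zeta,2\zeta,\dots,(N+1)\zeta$, and let $\Lambda\to\infty$. For
$\log\cD_\Lambda$ the limit is $0$, by \eqref{zero}. For $\Phi_\Lambda$ it is
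$c_B/48\pi$ times the same difference of the logarithm, which is a nonzero
number independent of $\zeta$. For large $\zeta$ this contradicts
$\log\cD_\Lambda=-\Phi_\Lambda+o(1)$. \qed

\subsection{Proof of Proposition \ref{reduce}}
Suppose that $P$ is $G^s$ hypoelliptic at $p$ for some $s\in[1,s_0)$, and that
$\zeta_0\in\cZ$. We may assume $\im\zeta_0<0$. Choose $a>|\im\zeta_0|$ such
that $\cZ$ misses the lines $\im\zeta=\pm a$. Then choose $\tau_0\ge1$ such that
\begin{equation}\label{tau0}
a\tau_0^{-w/m}\le\delta_1/2 .
\end{equation}

\subsubsection{The test functions}
Fix an integer $k_*$ with $2k_*\min(1,w)>m$. Let
$F(z)=\exp(-K(z-z_*)\cdot(z-z_*))$, with arbitrary $K>0$ and $z_*\in\CC^2$. Put
$$f=e^{i\tau_0t/h}\tilde f,\qquad
\tilde f=F(z)\,e^{-t^2}\exp\big(-\e^{-m}(x\cdot x)^{k_*}\big).$$
The last factor tends to $1$ locally uniformly. It is bounded on the boxes,
because there either $x\cdot x$ has small argument or
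$|x|\le C\e^{\min(1,w)}$.

So $\tilde f=O(e^{-c(|z|^2+t^2)})$ on the box about $(z,t)$. The size of the
boxes and $\delta_1$ can be fixed independently of $F$, in such a way that the
flow of $T$ for $|\sigma|\le\delta_1$ stays in the box.

\begin{Lemma}\label{freq}
There are a constant $C_1$, a cutoff $\psi(x)$ equal to $1$ near $0$, and
functions $u=u_\e\in C_0^\infty(U)$ with the following property. For each
$\ell\ge1$, all sufficiently small $\e$, and all $n\le\ell/h$,
$$\|D^nu\|_1\le h^{-C_1}(C_1\ell)^n,\qquad
\|D^n\cP u-\psi D^n(f/J)\|\le h^{-C_1}2^{-n}.$$
\end{Lemma}

The proof is in \S\ref{pffreq}. This is the only use of the hypoellipticity
assumption.

\subsubsection{Improving the bound}
Let $n_1=\lceil h^{-1/2}\rceil$ and $n_0=\lfloor a\tau_0^{1/s_0}/h\rfloor$.
Define $M_n=h^{-C_1}\tau_1\cdots\tau_n$, where
$$\tau_j=\tau_0h^{C_1/n_1}\quad(1\le j\le n_1),\qquad
\tau_j=\max\{\tau_0,(jh/a)^{s_0}\}\quad(j>n_1).$$
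Then $M_n\ge\tau_0^n$, with equality for $n_1\le n\le n_0$. Since
$1/s_0=1-w/m$, \eqref{tau0} gives $jh/\tau_j\le\delta_1/2$ for all $j$. Hence
\begin{equation}\label{tail}
\frac{n!}{(n-k)!}\Big(\frac h{\delta_1}\Big)^kM_{n-k}\le2^{-k}M_n .
\end{equation}

Put $\nu_n=\|D^nu\|_1$. We have $M_n\ge(nh/ea)^{s_0n}$ and $s_0>1$. So by Lemma
\ref{freq} we can fix $\ell$ so large that, for small $\e$,
\begin{equation}\label{ends}
\nu_n\le M_n\quad\text{for }n=0\text{ and for }\ell/2h\le n\le\ell/h .
\end{equation}
Expanding $(\tau_0+D)^n(\tilde f/J)$ and using \eqref{tail}, we also get
$\|D^n\cP u\|\le CM_n$ for $n_1\le n\le\ell/h$.

\begin{Lemma}\label{improve}
$\nu_n\le CM_n$ for all $n\le\ell/h$.
\end{Lemma}

\begin{proof}
Suppose that $\max_{n\le\ell/h}\nu_n/M_n\to\infty$ along a sequence $\e\to0$.
We pass to subsequences freely.

{\em I. The maximizing index.} The operator $D$ commutes with $H$, so
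$\nu_n^2$ is the $2n$-th moment of a positive measure. Thus $\log\nu_n$ is
convex. The sequence $\log M_n$ is affine on $[0,n_1]$ and on $[n_1,n_0]$. By
\eqref{ends}, the maximum is attained at an index $n$ with $n=n_1$ or
$n_0\le n\le\ell/2h$. We may assume that $\tau_{n+k}\to\tau$ for each fixed
integer $k$, and that
$$nh/\tau\to\delta,\qquad\delta=0\ \text{ or }\ \delta=a\tau^{-w/m}.$$
In both cases $A_\tau(t-i\delta)$ is invertible, uniformly in $t\in\RR$, by
Lemma \ref{spec}.

Put $v_k=D^{n+k}u/\nu_n$. Then $\|v_0\|_1=1$, and $\limsup\|v_k\|_1\le\tau^k$
for every integer $k$. Let $\pi$ be the spectral probability measure of $D$ at
$v_0$ for the norm $\|\cdot\|_1$. The bounds for $k=\pm1$ give
$\int(\xi/\tau-\tau/\xi)^2d\pi(\xi)\to0$, and all positive and negative moments
of $\pi$ are bounded. So any Laurent polynomial vanishing at $\pm\tau$ tends to
$0$ in $L^2(\pi)$.

One of the functions $v_1\pm\tau v_0$ has norm at least $\tau$. Suppose that it
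is $v=v_1+\tau v_0$; the other case reduces to this one by conjugating the
equation \eqref{lim} below. Then, in $\|\cdot\|_1$,
\begin{equation}\label{conc}
v_{k+1}+\tau v_k-\tau^kv\to0,\qquad(D-\tau)^jv\to0\quad(j=1,2).
\end{equation}

{\em II. The limit equation.} Add \eqref{leib} for $n+1$ to $\tau$ times
\eqref{leib} for $n$, and divide by $\nu_n$. The left side tends to $0$. By
maximality and \eqref{tail}, the terms with index $k$ on the right are
$O(2^{-k})$ in $\|\cdot\|_{-1}$. By \eqref{conc}, for fixed $k$ they equal
$\sum_l\frac{(-i\delta)^k}{k!}\cP_l^{(k)}\tau^lv+o(1)$. Summing the Taylor
series and using \eqref{cP}, we get
\begin{equation}\label{lim}
\big\|(H-i\tau\gamma)\cdot\Gamma\,(H-i\tau\gamma)v\big\|_{-1}\to0,
\end{equation}
where $\Gamma$ and $\gamma$ are evaluated at $(y,t-i\delta)$.

{\em III. The contradiction.} Let $\varphi(y,t)=\varphi_1(y/R,t/R)$, where
$\varphi_1$ is a cutoff equal to $1$ near $0$. Then
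$|H\varphi|\le C/R+o(1)$.

First test \eqref{lim} against $(1-\varphi)^2v$. From $[H_1,H_2]=2iD$ and
\eqref{conc} we have
$\|H(1-\varphi)v\|^2\ge2\tau\|(1-\varphi)v\|^2-o(1)$. Since $\re\Gamma\ge c$,
$$\limsup\|(1-\varphi)v\|^2\le C/R+C\sup\nolimits_{\varphi\ne1}|\gamma|^2 .$$
The right side tends to $0$ as $R\to\infty$, uniformly in $\e$.

Next define $\mathcal K(t)$ on $V_\tau$ by
$\langle A_\tau(t-i\delta)v',\mathcal K(t)v''\rangle=(v',v'')_{V_\tau}$. It is
smooth in $t$ and uniformly bounded. Test \eqref{lim} against
$\phi=\varphi\,\mathcal K(t)(\varphi v)$. By \eqref{conc},
$(D-\tau)\phi\to0$ in $L^2$.

On the fixed support of $\varphi$ the coefficients converge uniformly, and
$H-H^\tau=iy^\perp(D-\tau)$. So we may replace $H$ by $H^\tau$ on both $v$ and
$\phi$, with error $o(1)$. In particular $\limsup\|\phi\|_1\le C$, with $C$
independent of $R$. Moving the outer factor $\varphi$ onto $v$ costs $O(1/R)$.
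Hence
$$\limsup\int\|\varphi v\|_{V_\tau}^2dt\le C/R .$$

The two estimates show that $\|v\|\to0$. Testing \eqref{lim} against $v$ then
gives $\|Hv\|\to0$. This contradicts $\|v\|_1\ge\tau$.
\end{proof}

\subsubsection{Reaching the eigenvalue}
Write $\zeta_1=\tau_0^{-w/m}\zeta_0=t_1-i\delta$, and take
$n=\lfloor\delta\tau_0/h\rfloor$. Since $0<|\im\zeta_0|<a$, we have
$n_1\le n+k\le n_0$ for fixed $k$ and small $\e$. By Lemma \ref{improve}, the
functions
$$w_k=e^{-i\tau_0t/h}\tau_0^{-n-k}D^{n+k}u$$
and $(H^{\tau_0}+iy^\perp D)w_k$ are bounded in $L^2$. As
$w_{k+1}=(1+D/\tau_0)w_k$, along a subsequence all the $w_k$ have the same weak
limit $v$, and $v\in L^2(\RR_t;V_{\tau_0})$.

Multiply \eqref{leib} by $\tau_0^{-n}e^{-i\tau_0t/h}$ and pass to the limit in
distributions. The tail of the sum is again controlled by \eqref{tail}. For
almost every $t$ we obtain
$$A_{\tau_0}(t-i\delta)v(t)=\mathcal F(t-i\delta),\qquad
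\mathcal F(\zeta)=e^{-\zeta^2}(F/J_0)(\cdot,\zeta).$$
By Lemma \ref{spec} there is $\phi\ne0$ in $V_{\tau_0}$ with
$A_{\tau_0}(\zeta_1)^*\phi=0$. It does not depend on $F$, and it is continuous
by ellipticity. For $t$ near $t_1$,
$$|\langle\mathcal F(t-i\delta),\phi\rangle|
\le C|t-t_1|\,\|v(t)\|_{V_{\tau_0}} .$$
Since $|t-t_1|^{-1}$ is not locally square integrable,
$\langle\mathcal F(\zeta_1),\phi\rangle=0$.

Let $Z(\xi)\in\CC^2$ be the $z$-component of the image of $(\xi,t_1)$,
$\xi\in\RR^2$, under the flow of $T$ for $\e=0$ and time $-i\delta$. Since
$\kappa$ has order $-w$, we have $|Z'-I|\le C\delta_1$. Use $\xi$ in place of
$y$. The last identity says that
$$\int e^{-K(Z(\xi)-z_*)\cdot(Z(\xi)-z_*)}\,\overline{\phi(\xi)}\,
\det Z'(\xi)\,d\xi=0$$
for all $K$ and $z_*$. Take $z_*=Z(\xi_*)$, multiply by $K/\pi$, and let
$K\to\infty$. For small $\delta_1$ these kernels form an approximate identity,
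as in \cite{BT}. So $\phi(\xi_*)=0$ for every $\xi_*$, a contradiction. \qed

\subsection{Proof of Theorem \ref{main}(ii)}
Let $w\le1$, $s\ge s_0$ and $Pu\in G^s$. Then $u$ is smooth, and it is $G^s$
away from $p$. After a Gevrey cutoff we may assume $u\in C_0^\infty(U)$.

Fix a small $\epsilon_1>0$. For large $N$ define $\e$ by
$\e^{-m}=(N/\epsilon_1)^s$. Then $Nh\le\epsilon_1$. Because $w\le1$, the boxes
have diameter $O(\e^w)$ in the variable $x$. So in a box scaled to unit size,
the derivatives of $Pu$ of order $k\le N$ are $O((C/h)^k)$. Hence
$$\|D^n\cP u\|\le h^{-C}C^n\qquad(n\le N).$$

Put $e_n=\|WD^nu\|+\|D^nu\|$. We have $[W_1,W_2]=i(\lambda/J)D$ and
$W_j^*=-W_j+O(h)$. Apply the commutator to $D^{n-1}u$ and pair with $D^nu$:
$$\int(\lambda/J)|D^nu|^2\le C\|WD^{n-1}u\|\,e_n .$$
Here $\lambda/J\ge c$ for $\rho\ge1$. The region $\rho\le1$ is controlled by the
Poincar\'e inequality in the radial direction, since $y\cdot W=y\cdot\nabla_y$.
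Therefore
\begin{equation}\label{low}
\|D^nu\|\le C\|WD^nu\|+Ce_{n-1}.
\end{equation}

Let $e_n^*=\max_{j\le n}e_j$. We have $\binom nkh^kk!\le\epsilon_1^k$, and
commuting $W$ with $T$ produces only a bounded multiple of $D$. So
\eqref{cauchy} gives
$$\|D^j\Gamma Wu-\Gamma WD^ju\|\le C\epsilon_1e_j^*\qquad(j\le N).$$
In the same way
$$\|[D^n,W^*]\Gamma Wu\|\le C\epsilon_1\max_{j\le n}\|D^j\Gamma Wu\|
\le C\epsilon_1e_n^* .$$
Pairing $D^n\cP u$ with $D^nu$ now yields
$$\|WD^nu\|^2\le C(\epsilon_1+\e)(e_n^*)^2+C\|D^n\cP u\|\,e_n^* .$$
With \eqref{low} and small $\epsilon_1$, this gives
$e_n^*\le C(e_{n-1}^*+\|D^n\cP u\|)$. As $e_0\le h^{-C}$, we get
$e_n\le h^{-C}C^n$ for $n\le N$.

Apply Lemma \ref{partial} on the boxes, with $S=T$ and $\Lambda=C/h$. It gives
$\|(h\d_t)^Nu\|\le h^{-C}C^N$. In the original coordinates this reads
$\|\d_t^Nu\|_{L^2}\le C^{N+1}N^{sN}$, for all large $N$. A last application of
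Lemma \ref{partial}, in the original coordinates with $S=\d_t$ and
$\Lambda=CN^s$, shows that $u\in G^s$. \qed

\section{Proof of auxiliary Lemmas}

\subsection{Proof of Lemma \ref{partial}}\label{pfpartial}
Bounds of the form $(C\Lambda)^{|\beta|}$, for $|\beta|\le N\le\Lambda$, are
preserved by analytic changes of variables and under powers of analytic vector
fields. This follows from Cauchy's estimates applied to Taylor polynomials. So
we may work locally with $S=\d_3$, and the last assertion follows from the
others.

The pair $(Q,\d_3^2)$ is elliptic. For concentric balls $\Omega\subset\Omega'$
whose radii differ by $c/\Lambda$,
$$\|\nabla^2v\|_\Omega+\Lambda\|\nabla v\|_\Omega\le
C\big(\|Qv\|_{\Omega'}+\|\d_3^2v\|_{\Omega'}+\Lambda^2\|v\|_{\Omega'}\big).$$
Write $\beta'=\beta_1+\beta_2$. We claim that, for a large constant $K$,
$$\|\d^\beta u\|\le K^{\beta'}(K^2\Lambda)^{|\beta|}$$
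on the ball of relative radius $1-j/6N$, where $j=2|\beta|+\beta'$. We use
induction on $j$. The case $\beta'=0$ is the hypothesis, and the case
$|\beta|=1$ follows by taking $v=u$.

Otherwise write $\d^\beta u$ as a second derivative of $v=\d^{\tilde\beta}u$,
with $\tilde\beta'<\beta'$. Relative to the claimed bound, the terms
$\d_3^2v$, $\Lambda^2v$ and $\d^{\tilde\beta}Qu$ gain a factor at most $C/K$.
The commutator $[Q,\d^{\tilde\beta}]u$ consists of derivatives of order
$|\beta|-k$, $k\ge1$. They contain at most $\beta'+1$ factors $\d_1,\d_2$, and
their coefficients total at most $(CN)^k$. So they gain
$K\sum_{k\ge1}(C/K^2)^k$. This closes the induction. \qed

\subsection{Proof of Lemma \ref{spec}}\label{pfspec}
(i) We have $\|H^\tau v\|^2\ge2\tau\|v\|^2$ and
$$\re\langle A_\tau(\zeta)v,v\rangle\ge
c\|H^\tau v\|^2-C\tau^2\|\gamma_0v\|^2 .$$
The function $\gamma_0$ tends to $0$ as $|y|+|\re\zeta|\to\infty$. So
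$A_\tau(\zeta)$ is a compact perturbation of a coercive operator, and it is
itself coercive for large $|\re\zeta|$.

(ii), (iii) For real $\zeta$ we use the standard inequalities $L(\zeta)\ge B$
and $e^{-\theta L}(z,z)\le(4\pi\theta)^{-1}$. An eigenfunction with eigenvalue
at most $E$ has half of its mass in $\{B\le2E\}$. The diagonal of the
corresponding spectral projection is $O(E)$. So the number of these eigenvalues
is at most
\begin{equation}\label{count}
CE\,|\{B\le2E\}|\le CE^2\qquad(E\ge1),
\end{equation}
uniformly in $\zeta$. Also, $0$ is not an eigenvalue. In particular
$\|\Lambda(L(0)+\Lambda)^{-1}\|_3^3\le C\Lambda^2$ in the Schatten norm, and
$\log\cD_\Lambda(0)\ge-C\Lambda^2\log\Lambda$ for large $\Lambda$.

Let $\zeta$ range over a bounded rectangle in $|\im\zeta|<\delta_1$ containing
$0$. Put $\mathfrak j=(J_0(y,\zeta)/J_0(y,0))^{1/2}$. It is bounded above and
below, its argument is $O(\delta_1)$, and
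$$|\nabla_y\mathfrak j|^2+|\gamma_0|^2\le C/J_0(y,0).$$
On the fixed space $L^2(J_0(y,0)^{-1}dy)$, with norm $|\cdot|$, consider the
forms
$\mathfrak b_\zeta(v,\phi)=\langle A_\tau(\zeta)\mathfrak jv,
\bar{\mathfrak j}\phi\rangle$ with domain $V_\tau$. They are holomorphic in
$\zeta$, and with constants independent of $\tau$,
$$\re\mathfrak b_\zeta(v,v)\ge c\,\mathfrak b_0(v,v)-C\tau^2|v|^2,\qquad
|\mathfrak b_\zeta(v,v)|\le C\big(\mathfrak b_0(v,v)+\tau^2|v|^2\big).$$
Let $S_\zeta$ be the associated sectorial operator. For real $\zeta$ it is
unitarily equivalent to $\tau^{2/m}L(\tau^{w/m}\zeta)$.

If $\Lambda\ge C\tau^2$ and $\Lambda'=\tau^{2/m}\Lambda$, then
$$(S_\zeta+\Lambda')^{-1}=(S_0+\Lambda')^{-1/2}\,O(1)\,(S_0+\Lambda')^{-1/2}.$$
So $\det_3(I-\Lambda'(S_\zeta+\Lambda')^{-1})$ is holomorphic and bounded by
$\exp(C\Lambda^2)$. It continues $\cD_\Lambda(\tau^{w/m}\zeta)$. It vanishes
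exactly when $S_\zeta$ has a kernel, that is, when $A_\tau(\zeta)$ has one.

Two values of $\tau$ can be compared using the same large $\Lambda$. By
uniqueness of analytic continuation, their zero sets agree after scaling. This
defines $\cZ$. It is symmetric because $\cD_\Lambda$ is real on $\RR$, and it
is finite in strips by (i). Taking the rectangle about the disc
$|\zeta|<\delta_1$, and $\tau=c\Lambda^{1/2}$, gives (iii). \qed

\subsection{Proof of Lemma \ref{heat}}\label{pfheat}
{\em I. Bounded times.} Consider any positive smooth field $B$. Suppose that at
a point $z$ there is a length $\rho$ such that
$$|\d^\beta B(z+\xi)|\le CB(z)\rho^{-|\beta|}(1+|\xi|/\rho)^C
\qquad(|\beta|\le3),$$
and that $\eta=(B(z)\rho^2)^{-1/2}\le1$. Our field has this property for large
$\zeta$, with $\rho=\rho(z,\zeta)$ and $\eta\approx\rho^{-m/2}$.

By the Feynman--Kac--It\^o formula \cite{S1},
$$e^{-\theta L}(z,z)=(4\pi\theta)^{-1}\,\mathbb E\,e^{i\Psi},$$
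where $\Psi$ is the flux through a Brownian loop based at $z$. Use the radial
gauge at $z$ and Taylor expand $B$. This gives
$\Psi=\Psi_0+\Psi_1+\Psi_2+\Psi_3$, where for $j\le2$
$$\Psi_j=\theta^{1+j/2}\sum_{|\beta|=j}\d^\beta B(z)\,I_\beta .$$
The $I_\beta$ are universal stochastic integrals with finite moments. Every
$L^p$ norm, $p<\infty$, of $\Psi_j$ is
$O(\eta^j\sigma^{1+j/2}(1+\sigma)^C)$, for $j\le3$.

Replace $e^{i\Psi}$ by $e^{i\Psi_0}(1+i\Psi_1+i\Psi_2-\Psi_1^2/2)$. The first
term gives the constant field kernel $Bk_0$. By rotation invariance, the term
linear in $\Psi_1$ has mean zero, and the last two terms give multiples of
$\Delta B$ and of $|\nabla B|^2$. This proves \eqref{exp}, with smooth universal
functions $k_1=O(\sigma)$ and $k_2=O(\sigma^2)$, and with
\begin{equation}\label{rem}
|R|\le CB\eta^3\sigma^{3/2}(1+\sigma)^C .
\end{equation}

To see that $k_1,k_2$ decay, take $B(z)=b(\eta z)$ with $b\ge1/2$ periodic and
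$b(0)=1$. Then $L\ge1/2$, so $e^{-\theta L}(0,0)\le Ce^{-\theta/4}$ for
$\theta\ge1$. Choose $b$ so that exactly one of $\nabla b(0)$, $\Delta b(0)$ is
nonzero. Then \eqref{rem} gives
$\eta^2|k_j(\theta)|\le Ce^{-\theta/4}+C\eta^3\theta^C$. Take
$\eta=e^{-\theta/12}$.

Return to the polynomial field. For a small $\epsilon>0$, \eqref{rem} shows
that the range $\sigma\le\eta^{-\epsilon}$ contributes at most
$$C\int B\eta^{5/2}dz\le C\int\rho^{-2-m/4}dz\to0\qquad(\zeta\to+\infty).$$

{\em II. Large times.} For $\sigma\ge\eta^{-\epsilon}$ the three explicit terms
in \eqref{exp} are exponentially small. Consider the heat kernel on a shell
$r\le\rho<2r$, and split the spectrum at $cr^d$. The upper part contributes at
most $e^{-c\theta r^d/2}/(2\pi\theta)$.

By \eqref{count}, the lower part has at most $Cr^{2d}$ eigenfunctions, and
their eigenvalues are at least $\min B\ge c$. Each has mass
$O(\exp(-cr^{m/2}))$ in the shell. This is Agmon's estimate, using $L\ge B$ and
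a weight which vanishes for $\rho\le r/4$ and has gradient a small multiple of
$r^{d/2}$.

So the shell contributes $O(\exp(-r^c))$. Summing over dyadic
$r\ge\zeta^{1/w}$ proves the assertion about $R$. The constant \eqref{const} is
computed in the Appendix. \qed

\subsection{Proof of Lemma \ref{freq}}\label{pffreq}
We first work in the variable $x$. For small $U$, the Poincar\'e inequality
along $X_1$ and the Lax--Milgram lemma give a bounded right inverse $\mathcal G$
of $P$ on $L^2(U)$. Put $u'=-\e^{-2}\mathcal Gf$, so that $\cP u'=f/J$.

Since $m\ge2$ and $m\ge2w$, for $x\in U$ and real $|\xi|\le1$ we have
\begin{equation}\label{fb}
|f(x+i\xi)|\le C\exp\big(\e^{-m}(C|\xi|-|x|^{2k_*})\big).
\end{equation}
By Cauchy's estimates, $f$ has norm $O(\exp(C\e^{-m/s}))$ in a fixed Banach
space of $G^s$ functions on $U$. By assumption, $\mathcal G$ maps each element
of that space to a function which is $G^s$ near $0$. Baire's theorem then gives
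a fixed neighborhood of $0$ on which
$$\|\d^\beta\mathcal Gf\|_{L^2}\le C^{|\beta|+1}|\beta|!^s\exp(C\e^{-m/s}).$$

Given $k$, let $j=k+\lceil\e^{-m/s}\rceil$. Take a cutoff $\psi_j$, equal to $1$
on a fixed smaller neighborhood $U'$, whose derivatives of order $i\le j$ are
$O((Cj)^i)$. Then $\|\d_t^j\psi_j\mathcal Gf\|\le(Cj^s)^j$ and
$\|\psi_j\mathcal Gf\|\le C$. Logarithmic convexity gives
$$\|\d_t^k\mathcal Gf\|_{L^2(U')}\le C^{k+1}(\e^{-m}+k^s)^k .$$

For $k\le2\ell/h$ we have $\e^mk^s=O(\ell^s\e^{m-s(m-w)})\to0$, because
$s<s_0$. In the rescaled variables, therefore,
$\|(h\d_t)^ku'\|\le h^{-C}C^k$ on $U'$ for small $\e$, with $C$ independent of
$\ell$. Apply Lemma \ref{partial} on the boxes, with $S=\d_t$ and
$\Lambda=C\ell/h$. It bounds $D^nu'$ and $HD^nu'$ by $h^{-C}(C\ell)^n$ on
compact subsets of $U'$, for $n\le\ell/h$.

Choose $1<s_1<s_0$ and a cutoff $\psi\in G^{s_1}$ supported in $U'$, equal to
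$1$ near $0$. Put $u=\psi u'$. By \eqref{fb}, $f$ is uniformly bounded on a fixed
complex neighborhood of the support of $\nabla\psi$, and $\lambda\ne0$ there.
So $\mathcal Gf$ is uniformly analytic there, by analytic hypoellipticity and
Baire's theorem.

On that set, $D$ is $-i\e^m$ times a uniformly analytic vector field in $x$.
Hence the terms of $D^nu$, $HD^nu$ and $D^n\cP u$ in which $\psi$ is
differentiated total at most $h^{-C}(C\e^mn^{s_1})^n\le h^{-C}2^{-n}$. This
proves both estimates. \qed

\section{Appendix}

\subsection{The constant \eqref{const}}
The functions $k_j$ are universal, so we may test \eqref{exp} on
$B=b(\eta z_1)$, with $b$ positive and periodic. After Fourier transformation
in $z_2$, the operator becomes $-\d^2+(\int_\xi^{z_1}B)^2$, where $\xi$ is the
zero of the potential. Let $E_n(\xi)$ be its eigenvalues. The mean over a
period of the diagonal of the heat kernel equals the mean of
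$(2\pi)^{-1}B(\xi)\sum_ne^{-\theta E_n(\xi)}$.

Second order perturbation theory shifts the $n$-th eigenvalue of $-\d^2+v^2$
under the perturbation $\beta_3v^3+\beta_4v^4$ by
$$\tfrac34\beta_4(2n^2+2n+1)-\tfrac1{16}\beta_3^2(30n^2+30n+11).$$
When $B(\xi)=1$ we have $\beta_3=B'$ and $\beta_4=B'^2/4+B''/3$. Put
$\nu=2n+1$ and $\varphi=\log B$. By scaling,
$$E_n=\nu B+\frac{\nu^2+1}8\varphi''-\frac{\nu^2}4\varphi'^2+O(\eta^3).$$

Let $S(\sigma)=\sum e^{-\nu\sigma}=1/(2\sinh\sigma)$. The terms of order
$\eta^2$ show that
$$k_1\varphi''+(k_1+k_2)\varphi'^2\qquad\text{and}\qquad
-\frac\sigma{16\pi}(S''+S)\varphi''+\frac\sigma{8\pi}S''\varphi'^2$$
have the same mean. After integration by parts, a term $f(\sigma)\varphi''$
becomes $-\sigma f'(\sigma)\varphi'^2$. Since $b$ is arbitrary,
$$k_1+k_2-\sigma k_1'=\frac\sigma{16\pi}\big(2S'+\sigma S''+\sigma S\big)' .$$

Integrate against $d\sigma/\sigma$. The term $\sigma k_1'$ contributes nothing,
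because $k_1$ vanishes at $0$ and at infinity. From
$S=\frac1{2\sigma}-\frac\sigma{12}+O(\sigma^3)$, the expression in parentheses
tends to $-\frac16+\frac12=\frac13$ at $0$. It vanishes at infinity. The
integral is therefore $-1/(48\pi)$. \qed

\end{document}
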